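\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\bE}{\mathbb E}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\End}{End}
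\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}

\begin{document}

\title{Torsion diagonal cycles in one-parameter families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Galois invariants in the torsion cohomology of nonzero weight of a principally polarized abelian variety by a polynomial in its height and in the degree of its field of definition. We deduce that in a one-parameter family of curves over $\Qbar$ the Gross--Kudla--Schoen diagonal cycle is torsion on only finitely many complex fibres, unless its normal function is torsion or is supported on a variation of rank two. In particular, the cycle has infinite order modulo algebraic equivalence for all but finitely many complex plane quartics in the $S_4$-symmetric pencil.
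\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the set of fibres, in a one-parameter family of curves, on which the Gross--Kudla--Schoen diagonal cycle becomes torsion. Our main tool is a new bound for the order of torsion cycles over number fields of varying degree. Together with point counting, it gives an analogue in codimension two of the theorems of Masser--Zannier on torsion values of sections of abelian schemes.

\subsection{Statement of the main results}

Let $A$ be an abelian variety over a number field $K$, with adelic Tate module $TA=\prod_\ell T_\ell A$ and stable Faltings height $h_F(A)$, and put
\[
H(A/K)=\max\{2,\,[K:\Q],\,h_F(A)\}.
\]
Fix integers $a\geq 1$ and $b$ with $a+2b\neq 0$. The Weil bounds show that the $G_K$-invariants of $(TA)^{\otimes a}(b)\otimes\Q/\Z$ are finite, but the estimate obtained from Frobenius elements is exponential in $[K:\Q]$. Our first result is a polynomial estimate.

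\begin{thmintro}\label{thmA}
There is a constant $\kappa=\kappa(g,a,b)$ such that
\[
\#H^0\bigl(K,(TA)^{\otimes a}(b)\otimes\Q/\Z\bigr)\leq H(A/K)^{\kappa}
\]
for every principally polarized abelian variety $A$ of dimension $g$ over a number field $K$.
\end{thmintro}

For $(a,b)=(1,0)$ this is a known bound on $A(K)_{\tors}$ (see \cite{GR14}), and Masser--W\"ustholz \cite{MW95} treated the Galois-equivariant endomorphisms of $A[n]$. Those results rest on isogeny estimates, which see subgroups of powers of $A$ but do not directly see higher tensors. We use invariant theory to show that an invariant tensor modulo $N$ forces a congruence on a determinant character, and we rule out this congruence by class field theory. No form of the Mumford--Tate conjecture is needed. Geometric invariant theory was combined with an integral form of Faltings' theorem by Richard--Yafaev \cite{RY}, to bound Galois orbits in a fixed generalized Hecke orbit. The class field theory step follows the classical argument for CM abelian varieties (see \cite{Sil88}).

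The second part of the paper applies Theorem~\ref{thmA} to cycles. Let $C$ be a smooth projective curve of genus $g\geq 3$. On $C^3$, let $\Delta_{123}$ be the small diagonal, $\Delta_{ij}$ the diagonal divisors, and $K_i$ the pullbacks of the canonical class. Set
\[
\Delta(C)=(2g-2)^2\Delta_{123}-(2g-2)(\Delta_{12}K_3+\Delta_{13}K_2+\Delta_{23}K_1)+\sum_{i<j}K_iK_j\in\CH^2(C^3).
\]
This homologically trivial class is $(2g-2)^2$ times the modified diagonal of \cite{GS95}, based at a $(2g-2)$-th root of the canonical class. It is torsion if and only if the Ceresa cycle with the same base is torsion \cite[Thm.~1.5.5]{Zha10}.

Let $S$ be a smooth connected curve over $\Qbar\subset\C$, and let $f:\mathcal C\to S$ be a smooth projective family of connected curves of genus $g$. The Abel--Jacobi images of the cycles $\Delta_s=\Delta(C_s)$ form a normal function $\nu$ for the variation $\bV$ of weight $-1$ with fibres $H^3(C_s^3,\Z(2))$. Let $\bW\subset\bV_\Q$ be the smallest subvariation modulo which $\nu$ is torsion, and put
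\[
r(\nu)=\tfrac12\rank\bW\in\Z_{\geq 0}.
\]
We say that a Hodge structure has \emph{level one} if its Hodge types lie in $\{(0,-1),(-1,0)\}$.

\begin{thmintro}\label{thmB}
Suppose that $r(\nu)\geq 2$. There is a finite set $\Sigma\subset S(\Qbar)$ such that for all $s\in S(\C)\smallsetminus\Sigma$:
\begin{itemize}
\item[\rm(a)] $\Delta_s$ has infinite order in $\CH^2(C_s^3)$;
\item[\rm(b)] if $\bW_s$ has no nonzero Hodge substructure of level one, then $\Delta_s$ has infinite order modulo algebraic equivalence.
\end{itemize}
\end{thmintro}

\begin{rem}\hfill
\begin{itemize}
\item[(1)] Gao--Zhang \cite{GZ} and Kerr--Tayou \cite{KT} control the positive-dimensional components of the torsion locus in the moduli space of curves. The height inequality of \cite{GZ} also leaves only finitely many torsion fibres of each given degree. The new point in Theorem~\ref{thmB} is that the degrees are bounded.
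\item[(2)] Some hypothesis on $r(\nu)$ is necessary. Laga--Shnidman \cite{LS} showed that the family of bielliptic Picard curves has infinitely many torsion fibres, although its generic cycle is not torsion. If $r(\nu)=0$, the Beilinson--Bloch conjectures predict that $\Delta_s$ is torsion for all $s\in S(\Qbar)$.
\item[(3)] The proof follows the strategy of Pila--Zannier \cite{PZ08}, in the relative form of Masser--Zannier \cite{MZ12}. Theorem~\ref{thmA} supplies the lower bound for Galois orbits.
\end{itemize}
\end{rem}

Shnidman--Sweeting \cite[\S7]{SS} have conjectured finiteness statements of this kind, in the Chow group for all parameters and in the Griffiths group for Hodge generic parameters. Here we call a curve \emph{Hodge generic} if the Mumford--Tate group of its Jacobian is $\mathrm{GSp}_{2g}$. For families over $\Qbar$ with non-torsion normal function we obtain both statements.

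\begin{thmintro}\label{thmC}
Suppose that $\nu$ is not torsion and that some complex fibre of $f$ is Hodge generic. Then:
\begin{itemize}
\item[\rm(a)] $\Delta_s$ has infinite order in $\CH^2(C_s^3)$ for all but finitely many $s\in S(\C)$;
\item[\rm(b)] $\Delta_s$ has infinite order modulo algebraic equivalence for all but finitely many $s\in S(\C)$ with $C_s$ Hodge generic.
\end{itemize}
\end{thmintro}

Our last application concerns the pencil of $S_4$-symmetric plane quartics
\begin{equation}\label{eq:pencil}
C_t:\;x^4+y^4+z^4+(t-2)(x^2y^2+y^2z^2+z^2x^2)=0,\qquad t\neq 0,1,4,
\end{equation}
studied by Buhler--Schoen--Top \cite{BST97}. It contains the Fermat quartic, for which Bloch \cite{Blo84} proved that the Ceresa cycle has infinite order modulo algebraic equivalence. Shnidman--Sweeting \cite[Thm.~B]{SS} obtained the same conclusion for a set of $t$ of density one in any fixed number field.

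\begin{thmintro}\label{thmD}
For all but finitely many $t\in\C$, the cycle $\Delta(C_t)$ has infinite order modulo algebraic equivalence.
\end{thmintro}

\begin{rem}
Theorem~\ref{thmD} includes the fibres with complex multiplication, to which Theorem~\ref{thmB}(b) does not apply. We treat these by a second counting argument, modelled on \cite{Pil09b}.
\end{rem}

\begin{rem}
Our proofs do not determine the exceptional sets. In particular, we do not decide whether the exceptional set in Theorem~\ref{thmD} is empty, a possibility raised in \cite{SS}. We also do not treat families that are not defined over $\Qbar$.
\end{rem}

\part{Polynomial bounds for torsion cycles}

\section{Preliminaries}

This section records the results on cycles and on abelian varieties that we use as inputs.

\subsection{Cycles of codimension two}\label{subsec:cycles}

Let $X$ be a smooth projective complex variety with torsion-free integral cohomology. Let $J(X)$ be the intermediate Jacobian of $H^3(X,\Z(2))$, and let $\AJ:\CH^2(X)_{\hom}\to J(X)$ be the Abel--Jacobi map. The subgroup $A^2(X)$ of algebraically trivial classes is divisible. Its image $J_a(X)\subset J(X)$ is the subtorus attached to a Hodge substructure $H_a(X)$ of level one. We need two further facts.
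\begin{itemize}
\item[(C1)] Bloch's map $\lambda:\CH^2(X)_{\tors}\to H^3_{\text{\rm\'et}}(X,\Q/\Z(2))$ is injective. It is compatible with automorphisms of $\C$, and it agrees with $\AJ$ up to sign. See \cite{Blo79}, \cite{MS82} and \cite[Thm.~4.3]{CT93}.
\item[(C2)] The map $A^2(X)\to J_a(X)$ is bijective on torsion, and it is the universal regular homomorphism from $A^2(X)$ to an abelian variety \cite{Mur85}. Hence its kernel $\mathcal K(X)$ is torsion-free and is compatible with automorphisms of $\C$.
\end{itemize}

\begin{definition}
A class $z\in\CH^2(X)_{\hom}$ is \emph{negligible} if $\AJ(z)$ is torsion and a nonzero multiple of $z$ lies in $A^2(X)$. Its \emph{level} is the order of $\AJ(z)$.
\end{definition}

Every torsion class is negligible.

\begin{lemma}\label{lem:negligible}
Suppose that $X$ and $z$ are defined over a subfield $K\subset\C$, and that $z$ is negligible of level $N$. Then every conjugate of $z$ under $\Aut(\C)$ is negligible of level $N$, and $H^3_{\text{\rm\'et}}(X_{\overline K},\Q/\Z(2))^{G_K}$ contains an element of order $N$.
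\end{lemma}

\begin{proof}
As $A^2(X)$ is divisible, $z=z_1+z_2$ with $z_1$ torsion and $z_2\in A^2(X)$. The point $\AJ(z_2)$ is torsion, so by (C2) it is the image of a torsion element of $A^2(X)$. Thus $z=z'+z''$ with $z'$ torsion and $z''\in\mathcal K(X)$. Conversely, any such sum is negligible, and by (C1) its level is the order of $z'$. By (C2) this decomposition is unique and is compatible with $\Aut(\C)$. The first claim follows. Uniqueness also shows that $z'$ is fixed by $\Aut(\C/K)$, so $\lambda(z')$ is the required element.
\end{proof}

\subsection{Isogeny and endomorphism estimates}\label{subsec:estimates}

Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$, and write $H=H(A/K)$. The letter $\kappa$ denotes a constant depending only on $(g,a,b)$, which may change from one occurrence to the next. Since $H\geq 2$, multiplicative constants can be absorbed into $H^\kappa$.
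\begin{itemize}
\item[(A1)] The representation $V_\ell A$ is semisimple, with commutant $\End_K(A)\otimes\Q_\ell$ \cite{Fal83}.
\item[(A2)] If $A'$ is $K$-isogenous to $A$, there are $K$-isogenies $A\to A'$ and $A'\to A$ of degree at most $H^\kappa$ \cite[Thm.~1.4]{GR14}.
\item[(A3)] Let $\mathcal D$ be the discriminant of the form $(x,y)\mapsto\mathrm{tr}(xy\mid H_1(A(\C),\Z))$ on $\End(A_{\overline K})$. Then $0<|\mathcal D|\leq H^\kappa$ \cite[Theorem and \S6]{MW94}.
\end{itemize}
The form in \cite{MW94} is twisted by the Rosati involution. For a principal polarization this involution preserves $\End(A_{\overline K})$, so the two discriminants agree up to sign.

Let $Z$ be the centre of $\End(A_{\overline K})\otimes\Q$. Let $E\subset\Qbar$ be generated by $\sqrt{-1}$ and the images of all homomorphisms $Z\to\Qbar$. This is a CM field, Galois over $\Q$, of degree bounded in terms of $g$. We call $K$ \emph{large} if it contains $E$ and all endomorphisms of $A$ are defined over it. The field $E\cdot K(A[3])$ is large by \cite{Sil92}, and its degree over $K$ is bounded in terms of $g$.

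\section{Approximate invariants in tensor products}

In this section we bound the invariants of a tensor product of lattices in terms of its determinant. The constants will not depend on the prime $\ell$.

Let $L/\Q_\ell$ be a finite extension with ring of integers $\cO$ and valuation $v$, normalized by $v(\ell)=1$. Let $\Gamma$ be a group. By an \emph{irreducible lattice} we mean a free $\cO$-module $U$ of finite rank $n$, with an action of $\Gamma$ such that $U\otimes L$ is absolutely irreducible. By Burnside's theorem the $\cO$-span of $\Gamma$ is a lattice in $\End(U)$. By Nakayama's lemma it has a basis $\gamma_1,\dots,\gamma_{n^2}$ consisting of elements of $\Gamma$.

\begin{definition}
The \emph{defect} of $U$ is $\delta(U)=\frac12v\bigl(\det(\mathrm{tr}\,\gamma_i\gamma_j)\bigr)$.
\end{definition}

The defect depends only on $U\otimes L$. Since the trace form on $\End(U)$ is unimodular, $\delta(U)$ is also the valuation of the determinant of $\gamma_1,\dots,\gamma_{n^2}$ in a basis of $\End(U)$.

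\begin{proposition}\label{prop:git}
Given $a,n\geq 1$ and $b\in\Z$, there are positive integers $c,k,m$ with the following property. Let $\ell$, $L$ and $\Gamma$ be arbitrary, let $U_1,\dots,U_a$ be irreducible lattices of rank at most $n$, let $\chi:\Gamma\to\cO^\times$ be a character, and put $U=U_1\otimes\dots\otimes U_a\otimes\chi^b$. If an element of $(U\otimes L/\cO)^\Gamma$ has annihilator $\alpha\cO$, then for every $\sigma\in\Gamma$
\[
v(\alpha)\leq v(c)+m\sum_{i=1}^a\delta(U_i)+m\,v\bigl(\det(\sigma\mid U)^k-1\bigr).
\]
\end{proposition}

\begin{proof}
There are finitely many possibilities for the ranks $n_i$ of the $U_i$, so we may fix them. Let $\mathbf G=\prod_i\mathrm{GL}_{n_i}\times\mathbb G_m$ act on the affine space $\mathbf U=\bigotimes_i\mathbb A^{n_i}$ over $\Z$, the last factor acting by $b$-th powers. Put $\mathbf G'=\prod_i\mathrm{SL}_{n_i}$. Choose finitely many homogeneous generators of the algebra $\Qbar[\mathbf U]^{\mathbf G'}$, and let $k$ be a common multiple of their degrees.

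We first argue over $\Qbar$. Let $\xi\neq 0$ be a vector whose stabilizer $\mathbf G_\xi$ acts irreducibly on each $\Qbar^{n_i}$. We claim that
\begin{equation}\label{eq:det}
\det(\sigma\mid\mathbf U)^k=1\qquad\text{for all }\sigma\in\mathbf G_\xi.
\end{equation}
Write $\sigma=z\sigma'$ with $z$ central and $\sigma'\in\mathbf G'$. The element $z$ acts on $\mathbf U$ by a scalar $\zeta$, so $\sigma'$ preserves the line through $\xi$. If $\xi$ were unstable for $\mathbf G'$, Kempf's theorem \cite[Thm.~3.4 and Cor.~3.5]{Kem78} would give a proper parabolic subgroup of $\mathbf G'$ containing the stabilizer of this line. Then $\mathbf G_\xi$ would preserve a proper nonzero subspace of some $\Qbar^{n_i}$, contrary to our assumption. So one of the chosen generators $P$ has $P(\xi)\neq 0$. From
\[
P(\xi)=P(\sigma\xi)=\zeta^{\deg P}P(\xi)
\]
we get $\zeta^k=1$. As $\det(\sigma\mid\mathbf U)$ is a power of $\zeta$, this proves \eqref{eq:det}.

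Now consider the affine $\Z$-scheme of tuples $(\xi,\sigma,(\gamma_{ij}))$, where $\xi\in\mathbf U$ and $\sigma,\gamma_{ij}\in\mathbf G$, with $1\leq i\leq a$ and $1\leq j\leq n_i^2$. Let $I$ be the ideal generated by the coordinates of $\sigma\xi-\xi$ and of all the $\gamma_{ij}\xi-\xi$. Let $D_i$ be the determinant of the $i$-th components of $\gamma_{i1},\dots,\gamma_{in_i^2}$, viewed as vectors in the space of $n_i\times n_i$ matrices. If $D_i\neq 0$, these components have no common proper nonzero invariant subspace. Hence by \eqref{eq:det}, for every coordinate $\xi_\mu$ of $\xi$, the function
\[
F_\mu=\xi_\mu\,D_1\cdots D_a\bigl(\det(\sigma\mid\mathbf U)^k-1\bigr)
\]
vanishes at all zeros of $I$ over $\Qbar$. By the Nullstellensatz there are positive integers $c,m$ with $cF_\mu^m\in I$ for all $\mu$.

Finally, take the data in the statement, and assume $v(\alpha)>0$. The invariant element is the class of $\xi/\alpha$, where $\xi\in U$ has a unit coordinate $\xi_\mu$ and $\gamma\xi\equiv\xi\pmod\alpha$ for all $\gamma\in\Gamma$. Choose $\gamma_{ij}\in\Gamma$ with $v(D_i)=\delta(U_i)$. At the resulting $\cO$-point every element of $I$ is divisible by $\alpha$. In particular $\alpha$ divides $cF_\mu^m$, which is the desired inequality.
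\end{proof}

\section{Defects and determinants of Tate modules}

We now control the two variable terms in Proposition~\ref{prop:git} when $\Gamma=G_K$. We keep the notation of \S\ref{subsec:estimates} and assume that $K$ is large. A \emph{constituent} of $V_\ell A$ will mean an irreducible summand of $V_\ell A\otimes\Qbar_\ell$.

\subsection{Defects}

\begin{proposition}\label{prop:defect}
For every finite set $\mathcal P$ of primes there is a positive integer $M\leq H^\kappa$ such that $\delta(U)\leq v_\ell(M)$ for all $\ell\in\mathcal P$ and all stable lattices $U$ in constituents of $V_\ell A$.
\end{proposition}

\begin{proof}
Let $R_\ell\subset\End(V_\ell A)$ be the $\Z_\ell$-span of $G_K$. The algebra $B_\ell=R_\ell\otimes\Q_\ell$ is semisimple by (A1). Choose a maximal order $\mathfrak M_\ell$ of $B_\ell$ containing $R_\ell$.

Under left multiplication $\End(V_\ell A)\cong V_\ell(A^{2g})$, and $B_\ell$ is a direct summand of this representation. Let $Q_\ell$ be an $\mathfrak M_\ell$-stable lattice in a complement. There are abelian varieties $A_1,A_2$, both $K$-isogenous to $A^{2g}$, with
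\[
T_\ell A_1\cong R_\ell\oplus Q_\ell,\qquad T_\ell A_2\cong\mathfrak M_\ell\oplus Q_\ell\qquad(\ell\in\mathcal P).
\]
Applying (A2) twice to $A^{2g}$, we find an isogeny $\phi:A_1\to A_2$ of degree $M_0\leq H^\kappa$. On rational Tate modules $\phi$ is Galois-equivariant, hence $B_\ell$-linear. For $x\in\mathfrak M_\ell$ we therefore have
\[
\phi(M_0x,0)=M_0\,x\,\phi(1,0)\in M_0T_\ell A_2\subset\phi(T_\ell A_1).
\]
This shows that $M_0\mathfrak M_\ell\subset R_\ell$ for all $\ell\in\mathcal P$.

Let $U$ have rank $n\leq 2g$ over $\cO$. The algebra $B_\ell$ acts on $U\otimes L$ through a simple factor $B'$, with centre $F\subset L$, and $B'\otimes_FL=\End(U\otimes L)$. A maximal order of $B'$ has discriminant $\mathfrak p_F^{n^2(1-1/i)}$ over $\cO_F$, where $i$ is the Schur index of $B'$ (see \cite[\S\S14, 20]{Rei75}). Consequently
\[
\delta(U)\leq n^2v_\ell(M_0)+\begin{cases}0&\text{if }i=1,\\ n^2&\text{if }i>1.\end{cases}
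\]

Suppose that $\ell\nmid\mathcal D$. The radical of $\End(A)\otimes\mathbb F_\ell$ lies in the kernel of the trace form, so it is zero. Then $\End(A)\otimes\Q_\ell$ is a product of matrix algebras over fields. The same holds for its commutant $B_\ell$, and so $i=1$. By (A3) we may thus take $M=(M_0|\mathcal D|)^{4g^2}$.
\end{proof}

\subsection{Determinants}

The next result produces Galois elements that have the same determinants as homotheties. Let $\chi_\ell$ be the $\ell$-adic cyclotomic character.

\begin{proposition}\label{prop:homothety}
There are an integer $e=e(g)\geq 1$ and a subgroup $\cU\subset\widehat\Z^\times$ of index at most $[K:\Q]$ with the following property. For each $u\in\cU$ there is $\sigma\in G_K$ such that
\[
\chi_\ell(\sigma)=u_\ell^{2e},\qquad\det(\sigma\mid U)=u_\ell^{e\dim U}
\]
for every prime $\ell$ and every constituent $U$ of $V_\ell A$.
\end{proposition}

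\begin{proof}
Let $\theta$ be an algebraic Hecke character of $K$ of weight $w$ with values in $E$. As $K$ is totally imaginary, we may view it as a character $\theta:\mathbb A_{K,f}^\times\to E^\times$ with open kernel, whose restriction $\theta_{\rm alg}$ to $K^\times$ is algebraic. We have $\theta(x)\overline{\theta(x)}=\mathbf N(x)^w$, where $\mathbf N(x)$ is the norm of the ideal of $x$. The associated Galois characters are given by
\[
\theta_\ell(\mathrm{art}_K(x))=\theta(x)\,\theta_{\rm alg}(x_\ell)^{-1}\in(E\otimes\Q_\ell)^\times.
\]
The infinity type of $\theta$ is invariant under $\Gal(\Qbar/E)$, and $E\subset K$ is Galois over $\Q$. It follows that $\theta_{\rm alg}=\eta\circ N_{K/E}$, where
\[
\eta(y)=\prod_{\rho\in\Gal(E/\Q)}\rho(y)^{n_\rho},\qquad n_\rho+n_{\bar\rho}=w.
\]

Put $\cU=\widehat\Z^\times\cap E^\times N_{K/E}(\mathbb A_{K,f}^\times)$. By class field theory it has index at most $[K:E]$. Given $u\in\cU$, choose $x\in\mathbb A_{K,f}^\times$ and $y\in E^\times$ with $N_{K/E}(x)=yu^{-1}$, and let $\sigma_0\in G_K$ lift $\mathrm{art}_K(x)$. Then
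\[
\theta_\ell(\sigma_0)=\zeta\cdot u_\ell^{w[E:\Q]/2},\qquad\zeta=\theta(x)\eta(y)^{-1}\in E^\times.
\]
Each $\theta_\ell$ has compact image, so $\zeta$ is a unit. Moreover $\zeta\bar\zeta=\mathbf N(x)^wN_{E/\Q}(y)^{-w}=1$. Hence $\zeta$ is a root of unity. Setting $\sigma_1=\sigma_0^{\#\mu(E)}$ and $e_1=\#\mu(E)\,[E:\Q]/2$, we obtain
\begin{equation}\label{eq:hecke}
\theta_\ell(\sigma_1)=u_\ell^{e_1w}
\end{equation}
for all $\theta$ and all $\ell$ simultaneously.

By (A1), the isotypic components of $V_\ell A\otimes\Qbar_\ell$ are the eigenspaces of $Z$. The determinant of an eigenspace of dimension $w$ comes from an algebraic Hecke character of weight $w$ with values in $E$ \cite[Chs.~I--II]{Rib76}. Likewise $\chi_\ell$ comes from the norm character, of weight $2$. A constituent has multiplicity at most $2g$ in its isotypic component. Thus \eqref{eq:hecke} gives the result with $\sigma=\sigma_1^{(2g)!}$ and $e=(2g)!\,e_1$. This integer is bounded in terms of $g$, and passing to a further power of $\sigma$ makes it depend on $g$ alone.
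\end{proof}

\begin{lemma}\label{lem:elementary}
Let $\cU\subset\widehat\Z^\times$ be a subgroup of index at most $d$. If $u^k\equiv 1\pmod N$ for all $u\in\cU$, then $N\leq c(k)\,d^2$.
\end{lemma}

\begin{proof}
The $k$-torsion of $(\Z/N)^\times$ has at most $2k^{\omega(N)}$ elements, so $\varphi(N)\leq 2d\,k^{\omega(N)}$. On the other hand $\varphi(N)k^{-\omega(N)}\gg_kN^{1/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}

We may assume that $K$ is large. The group to be bounded embeds in $(\Q/\Z)^{(2g)^a}$, so it is enough to show that each of its elements has order at most $H^\kappa$. Fix an element of order $N$. Let $M$ be given by Proposition~\ref{prop:defect} for the set of prime divisors of $N$. Let $c,k,m$ be given by Proposition~\ref{prop:git} with $n=2g$, and let $e,\cU$ be as in Proposition~\ref{prop:homothety}.

Let $\ell\mid N$. For a sufficiently large $L/\Q_\ell$, the module $T_\ell A\otimes\cO$ has a stable filtration whose graded pieces are irreducible lattices. This induces a filtration of $(T_\ell A)^{\otimes a}(b)\otimes\cO$ with at most $(2g)^a$ graded pieces, each of the form $U=U_1\otimes\dots\otimes U_a\otimes\chi_\ell^b$. If $\sigma$ is attached to $u\in\cU$, then
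\[
\det(\sigma\mid U)=u_\ell^{e(a+2b)\rank U}.
\]
Put $k'=k\,e\,|a+2b|\cdot\bigl((2g)^a\bigr)!$, which is nonzero by hypothesis. We apply Proposition~\ref{prop:git} to each graded piece and use the left exactness of invariants. This gives
\[
v_\ell(N)\leq(2g)^a\bigl(v_\ell(c)+am\,v_\ell(M)+m\,v_\ell(u_\ell^{k'}-1)\bigr)\qquad\text{for all }u\in\cU.
\]

Let $N_1$ be the largest divisor of $N$ such that $u^{k'}\equiv 1\pmod{N_1}$ for all $u\in\cU$. For each $\ell\mid N$, either $v_\ell(N_1)=v_\ell(N)$, or $v_\ell(N_1)=v_\ell(u_\ell^{k'}-1)$ for some $u\in\cU$. Therefore $N$ divides $(cM^{am}N_1^m)^{(2g)^a}$. Since $N_1\leq c(k')[K:\Q]^2$ by Lemma~\ref{lem:elementary}, we conclude that $N\leq H^\kappa$.\qed

\begin{corollary}\label{cor:order}
Let $C$ be a curve of genus $g$ over a number field $K\subset\C$. If $\Delta(C)$ is negligible, then its level is at most $H(\Jac(C)/K)^{\kappa}$, with $\kappa$ depending only on $g$.
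\end{corollary}

\begin{proof}
Let $T$ be the adelic Tate module of $\Jac(C)$. The K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
H^3_{\text{\rm\'et}}(C^3_{\overline K},\widehat\Z(2))\cong T^{\otimes3}(-1)\oplus T^{\oplus6}.
\end{equation}
Now combine Lemma~\ref{lem:negligible} with Theorem~\ref{thmA} for $(a,b)=(3,-1)$ and $(1,0)$.
\end{proof}

\part{Applications to diagonal cycles}

\section{Torsion values of normal functions}\label{sec:nf}

In this section we show that $\nu$ has few torsion values of a given order in a compact set. We return to the family $\mathcal C\to S$ of the Introduction.

\subsection{The Betti map}

The formula defining $\Delta(C)$ makes sense on $\mathcal C\times_S\mathcal C\times_S\mathcal C$. Hence $\nu$ is admissible, and it corresponds to an extension
\[
0\longrightarrow\bV\longrightarrow\bE\longrightarrow\Z\longrightarrow0
\]
of admissible variations of mixed Hodge structure on $S(\C)$. Since $\bV_\Q$ is semisimple, the subvariations modulo which $\bE_\Q$ splits are closed under intersection, and $\bW$ is the smallest of them. The splitting modulo $\bW$ defines a subvariation $\bE'\subset\bE_\Q$, which is an extension of $\Q$ by $\bW$.

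Trivialize these local systems on the universal cover $\widetilde S$ of $S(\C)$. Write $V_\Z$ and $W$ for the fibres of $\bV$ and $\bW$. Let $\mathbf A$ be the affine space of vectors in the fibre of $\bE'$ that map to $1$; it is a torsor under $W$. For $s\in\widetilde S$, the set
\[
\Phi(s)=F^0\bE'_s\cap\mathbf A(\C)
\]
is an affine subspace of dimension $r=r(\nu)$, with direction $F^0\bW_s$. As $W_\R\cong W_\C/F^0\bW_s$, it contains exactly one real point $\beta(s)$. The \emph{Betti map} $\beta:\widetilde S\to\mathbf A(\R)$ is real analytic, while $\Phi$ is holomorphic. Both are equivariant for the monodromy.

Fix an integral vector $e_0$ of $\bE$ mapping to $1$. Under $J(C_s^3)\cong V_\R/V_\Z$, and up to a sign convention,
\begin{equation}\label{eq:betti}
\nu(s)=\beta(s)-e_0\pmod{V_\Z}.
\end{equation}

\subsection{Monodromy}

Let $\mathbf H\subset W\rtimes\mathrm{GL}(W)$ be the algebraic monodromy group of $\bE'$, viewed as a group of affine transformations of $\mathbf A$.

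\begin{lemma}\label{lem:monodromy}
If $\nu(s_0)$ is torsion for some $s_0$, then $\mathbf H$ contains the group $W$ of all translations.
\end{lemma}

\begin{proof}
Let $W'=\mathbf H\cap W$. It is a monodromy-stable subspace of $W$, contained in $\mathbf H^\circ$. By Andr\'e's theorem \cite[Thm.~1]{And92}, $\mathbf H^\circ$ is normal in the Mumford--Tate group of a very general fibre of $\bE'$. So $W'$ is stable under that group, and it defines a subvariation $\bW'\subset\bW$.

The monodromy of $\bE'/\bW'$ factors through $\mathbf H/W'$. This is the algebraic monodromy group of the polarizable variation $\bW$, so it is reductive. Hence $H^0(S(\C),\bE'/\bW')$ surjects onto $\Q$. By the theorem of the fixed part \cite{SZ85}, this space is a constant subvariation of $\bE'/\bW'$. It is an extension of $\Q$ by $H^0(S(\C),\bW/\bW')$.

The latter Hodge structure is a direct summand of $(\bW/\bW')_{s_0}$, and $(\bE'/\bW')_{s_0}$ is split because $\beta(s_0)$ is rational. So the constant extension splits, and therefore $\bE'/\bW'$ splits. By the minimality of $\bW$ we get $W'=W$.
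\end{proof}

Let $\mathbf Y$ be the variety of $r$-dimensional affine subspaces of $\mathbf A_\C$, and let $\pi:\mathbf Y\to\mathrm{Gr}(r,W_\C)$ send a subspace to its direction. The fibres of $\pi$ have dimension $r$, and they are the orbits of $W_\C$. Let $\mathbf P$ and $\mathbf B$ be the Zariski closures of $\Phi(\widetilde S)$ and $\pi\Phi(\widetilde S)$. Both are irreducible.

\begin{proposition}\label{prop:transcendence}
Suppose that $r\geq 2$ and that $\nu$ takes at least one torsion value. Then:
\begin{itemize}
\item[\rm(i)] $\mathbf P=\pi^{-1}(\mathbf B)$;
\item[\rm(ii)] the fibres of $\beta$ have no accumulation point in $\widetilde S$;
\item[\rm(iii)] the image of $\beta$ contains no semialgebraic set of positive dimension.
\end{itemize}
\end{proposition}

\begin{proof}
The variety $\mathbf P$ is stable under the monodromy, hence under $\mathbf H$. By Lemma~\ref{lem:monodromy} it is a union of fibres of $\pi$. It is also closed and dominates $\mathbf B$, which proves (i).

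For a fixed $x\in\mathbf A(\R)$, the equation $\beta(s)=x$ is the holomorphic condition $x\in\Phi(s)$. If its solutions accumulate, then $\beta$ is constant. In that case $x$ is fixed by $\mathbf H$, which contradicts Lemma~\ref{lem:monodromy}. This proves (ii).

Suppose that the image of $\beta$ contains a semialgebraic arc. Its Zariski closure $\mathbf Z\subset\mathbf A_\C$ has dimension one. The constructible set
\[
\mathbf P'=\{Y\in\pi^{-1}(\mathbf B):Y\cap\mathbf Z\neq\emptyset\}
\]
is the image of $\mathbf B\times\mathbf Z$ under $(F,z)\mapsto z+F$. Its dimension is therefore at most $\dim\mathbf B+1$. It contains $\Phi(s)$ for uncountably many $s$, so its closure contains $\mathbf P$ by analytic continuation. But $\dim\mathbf P=\dim\mathbf B+r$ by (i), and $r\geq2$. This proves (iii).
\end{proof}

\subsection{Counting}

We use the theorem of Pila--Wilkie \cite{PW06}, in the version for algebraic points given in \cite[Thm.~1.6]{Pil09a}.

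\begin{theorem}\label{thm:PW}
Let $Y\subset\R^n$ be a compact subanalytic set containing no semialgebraic set of positive dimension, and let $k\geq1$ and $\epsilon>0$. The number of points of $Y$ whose coordinates are algebraic of degree at most $k$ and of multiplicative height at most $B$ is $O_{Y,k,\epsilon}(B^\epsilon)$.
\end{theorem}

\begin{corollary}\label{cor:count}
Suppose that $r(\nu)\geq2$. For every compact set $\Omega\subset S(\C)$ and every $\epsilon>0$,
\[
\#\{s\in\Omega:N\nu(s)=0\}\ll_{\Omega,\epsilon}N^\epsilon.
\]
In particular, $\nu(s)$ is torsion for only countably many $s\in S(\C)$.
\end{corollary}

\begin{proof}
We may assume that $\nu$ takes a torsion value, and that $\Omega$ is a closed coordinate disc, which we lift to $\widetilde S$. The fibres of $\beta|_\Omega$ are finite by Proposition~\ref{prop:transcendence}(ii). They have bounded cardinality, since $\beta|_\Omega$ is subanalytic. By \eqref{eq:betti}, the points to be counted map to points of $N^{-1}V_\Z$ in the compact set $\beta(\Omega)-e_0$. These are rational points of height $O(N)$. We conclude by Proposition~\ref{prop:transcendence}(iii) and Theorem~\ref{thm:PW}.
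\end{proof}

\section{Heights of diagonal cycles}

This section recalls the height inequality of Gao--Zhang and applies it to negligible cycles. For $s\in S(\Qbar)$, let $\langle\Delta_s,\Delta_s\rangle$ be the absolute Beilinson--Bloch height. It is defined unconditionally in \cite{GS95}, and we use the sign convention of \cite{Zha10}. Let $h\geq 0$ be a Weil height attached to a divisor of positive degree on the smooth compactification of $S$.

\begin{theorem}[\cite{GZ}]\label{thm:GZ}
If $\beta$ is not constant, there are constants $c_1,c_2>0$ such that
\[
\langle\Delta_s,\Delta_s\rangle\geq c_1h(s)-c_2\qquad\text{for all }s\in S(\Qbar).
\]
\end{theorem}

\begin{proof}
We indicate how this follows from the results of \cite{GZ}. There the height of the modified diagonal is realized as the height function of an adelic line bundle on the moduli space of curves. It is also shown that the volume of the generic fibre of this bundle, on any subvariety, is the integral of the top power of the Betti form. Up to a positive constant, the Betti form on $S(\C)$ is the pullback of the polarization by $\beta$. It is semipositive, and it vanishes exactly where $d\beta$ does (see also \cite[\S13]{Hai13}). As $\beta$ is not constant, the family is not isotrivial and the integral over $S(\C)$ is positive. So the generic fibre of the bundle is big on $S$. The height inequality of Yuan--Zhang \cite[\S5.3]{YZ} gives the estimate outside a finite set, and we enlarge $c_2$ to include that set.
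\end{proof}

\begin{lemma}\label{lem:height0}
If $s\in S(\Qbar)$ and $\Delta_s$ is negligible, then $\langle\Delta_s,\Delta_s\rangle=0$.
\end{lemma}

\begin{proof}
This is clear when $\Delta_s$ is torsion. In general, a nonzero multiple of $\Delta_s$ is algebraically trivial over $\C$, hence over $\Qbar$. So it equals $\Gamma_*D$ for a smooth projective curve $Y/\Qbar$, a divisor $D$ of degree zero on $Y$, and a class $\Gamma\in\CH^2(Y\times C_s^3)$. The projection formula for the height pairing (\cite[\S4]{Bei87}; see also \cite{Kun01}) gives
\[
\langle\Gamma_*D,\Delta_s\rangle=\langle D,\Gamma^*\Delta_s\rangle,
\]
where the right side is, up to sign, the N\'eron--Tate pairing on $\Jac(Y)$. The point $\Gamma^*\Delta_s\in\Jac(Y)$ is the image of $\AJ(\Delta_s)$ under a homomorphism. It is therefore torsion, and the pairing vanishes.
\end{proof}

\section{Proof of Theorems \ref{thmB}, \ref{thmC}, and \ref{thmD}}

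\subsection{Proof of Theorem~\ref{thmB}}

Both parts will follow from the next statement.

\begin{theorem}\label{thm:main}
If $r(\nu)\geq2$, then $\Sigma=\{s\in S(\C):\Delta_s\text{ is negligible}\}$ is a finite subset of $S(\Qbar)$.
\end{theorem}

\begin{proof}
Assume that $\Sigma$ is not empty, and let $K_0$ be a number field over which the family is defined. The set $\Sigma$ is stable under $\Aut(\C/K_0)$ by Lemma~\ref{lem:negligible}, and countable by Corollary~\ref{cor:count}. A transcendental point has uncountably many conjugates, so $\Sigma\subset S(\Qbar)$.

The Betti map is not constant, by Proposition~\ref{prop:transcendence}(ii). Hence $h$ is bounded on $\Sigma$, by Theorem~\ref{thm:GZ} and Lemma~\ref{lem:height0}. Since $h_F(\Jac(C_s))\ll h(s)+1$, the Faltings heights are bounded above as well.

Choose a nonempty affine open subset $S^\circ\subset S$ and a finite morphism $x:S^\circ\to\mathbb A^1$, both defined over $K_0$. Let $s\in\Sigma\cap S^\circ$, put $d=[K_0(s):K_0]$, and let $N$ be the level of $\Delta_s$. In what follows the constants do not depend on $s$. Corollary~\ref{cor:order} gives
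\begin{equation}\label{eq:upper}
N\ll d^\kappa.
\end{equation}

Let $s_1,\dots,s_d$ be the conjugates of $s$ over $K_0$. The height of $x(s)$ is bounded, so $\sum_i\log^+|x(s_i)|\leq c_3d$. Thus at least $d/2$ of the $s_i$ lie in the compact set
\[
\Omega=\{s'\in S^\circ(\C):\log^+|x(s')|\leq2c_3\}.
\]
By Lemma~\ref{lem:negligible} we have $N\nu(s_i)=0$ for every $i$. Corollary~\ref{cor:count} with $\epsilon=1/(2\kappa)$, together with \eqref{eq:upper}, now gives $d\ll d^{1/2}$. So the points of $\Sigma$ have bounded degree and bounded height, and Northcott's theorem finishes the proof.
\end{proof}

Part (a) of Theorem~\ref{thmB} holds because torsion classes are negligible. For part (b), suppose that a nonzero multiple of $\Delta_s$ is algebraically trivial. Then a nonzero multiple of $\nu(s)$ lies both in $J_a(C_s^3)$ and in the subtorus attached to $\bW_s$. If $\bW_s$ has no nonzero substructure of level one, these two subtori have finite intersection. So $\nu(s)$ is torsion, and $s\in\Sigma$.\qed

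\subsection{Proof of Theorem~\ref{thmC}}

The cycle $\Delta(C)$ lies in the primitive part of $\bigwedge^3\mathfrak h^1(C)$ (see \cite[\S5]{Zha10}). Hence $\bW$ is contained in the primitive part $\mathbb P$ of $(\bigwedge^3R^1f_*\Q)(2)$. If $C_s$ is Hodge generic, the Hodge structure $\mathbb P_s$ is irreducible and has a nonzero component of type $(1,-2)$. Since there is such a fibre and $\bW\neq0$, we get $\bW=\mathbb P$. Its rank is $\binom{2g}{3}-2g\geq14$, so both assertions follow from Theorem~\ref{thmB}.\qed

\subsection{Proof of Theorem~\ref{thmD}}

Let $S=\mathbb A^1_\Q\smallsetminus\{0,1,4\}$, with the family \eqref{eq:pencil}. The group $S_4$ acts by the signed permutation matrices of determinant one; call this three-dimensional representation $\rho$. The quotient of $C_t$ by $z\mapsto-z$ is the genus one curve
\[
y^2=(t-4)\bigl(tx^4+2(t-2)x^2+t\bigr).
\]
Its Jacobian $E_t$ is a quadratic twist of the Legendre curve with parameter $1-t$. We have $H^1(C_t,\Q)\cong\rho\otimes H^1(E_t,\Q)$, and $\Jac(C_t)$ is isogenous to $E_t^3$.

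\begin{lemma}\label{lem:sym3}
For this family, $\bW_t\cong\Sym^3H^1(E_t,\Q)(2)$. In particular $r(\nu)=2$.
\end{lemma}

\begin{proof}
The cycle is invariant under $S_4\times S_3$, where $S_3$ permutes the factors of $C_t^3$. The representation $\rho$ is absolutely irreducible with trivial determinant, so
\[
H^3(C_t^3,\Q)^{S_4\times S_3}=\Bigl(\bigwedge\nolimits^3H^1(C_t,\Q)\Bigr)^{S_4}\cong\Sym^3H^1(E_t,\Q).
\]
Let $\mathbb P\subset\bV_\Q$ be the corresponding subvariation. It contains $\bW$, and it is irreducible as a local system because $E_t$ is not isotrivial. It remains to see that $\nu$ is not torsion.

The relative cycle defines a class in $H^1_{\text{\rm\'et}}(S,\mathbb P_\ell)$, which specializes to the $\ell$-adic Abel--Jacobi classes of the fibres. One of these specializations is nonzero for some $\ell$, by \cite[\S5]{SS} (or by \cite{Blo84}, for $t=2$). As $H^0(S_{\Qbar},\mathbb P_\ell)=0$, the class stays nonzero in
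\[
H^1_{\text{\rm\'et}}(S_{\Qbar},\mathbb P_\ell)\cong H^1(S(\C),\mathbb P)\otimes\Q_\ell.
\]
There it is the topological class of $\nu$, so $\nu$ is not torsion.
\end{proof}

If $E_t$ has no complex multiplication, then $\bW_t$ is irreducible and not of level one, so Theorem~\ref{thmB}(b) applies. The following proposition therefore completes the proof of Theorem~\ref{thmD}.

\begin{proposition}
There are only finitely many $t$ such that $E_t$ has complex multiplication and $\Delta_t$ has finite order modulo algebraic equivalence.
\end{proposition}

\begin{proof}
Let $t$ be such a parameter. Put $d=[\Q(t):\Q]$, let $D$ be the discriminant of $\End(E_t)$, and let $N$ be the order of $\Delta_t$ modulo algebraic equivalence. Siegel's theorem gives $|D|\ll d^3$, so it suffices to bound $d$. Since $j(E_t)$ has degree six as a function of $t$, we may assume that $|D|$ is large.

\emph{Step 1: the order.} Let $K\supset\Q(t)$ be large for $\Jac(C_t)$, with $[K:\Q]\ll d$. All constituents of the Tate modules are one-dimensional. So the element $\sigma$ attached to $u\in\cU$ in Proposition~\ref{prop:homothety} acts on the Tate module as the scalar $u^e$. By \eqref{eq:kunneth}, it acts on $H^3_{\text{\rm\'et}}(X,\Q/\Z(2))$ as $u^e$ too, where $X=C_t^3$.

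As $A^2(X)$ is divisible, the torsion subgroup of $\CH^2(X)/A^2(X)$ is $\CH^2(X)_{\tors}/A^2(X)_{\tors}$. By (C1) this is a subquotient of $H^3_{\text{\rm\'et}}(X,\Q/\Z(2))$. The class of $\Delta_t$ in it has order $N$ and is fixed by $\sigma$. Thus $u^e\equiv1\pmod N$ for all $u\in\cU$, and Lemma~\ref{lem:elementary} gives $N\ll d^2$.

\emph{Step 2: a transcendental function.} We use the notation of \S\ref{sec:nf}. The local system $\bW$ is irreducible, and $\bE'$ is not split as a local system by the proof of Lemma~\ref{lem:sym3}. So $\mathbf H$ is not reductive, and $\mathbf H\cap W=W$. As in Proposition~\ref{prop:transcendence}(i), it follows that $\mathbf P=\pi^{-1}(\mathbf B)$.

On $\widetilde S$, let $\omega_s$ be the holomorphic differential of $E_s$ with periods $1$ and $\tau(s)$ in a flat basis. Let $\varpi(\tau(s))\in F^1\bW_s$ correspond to $\omega_s^3$, and write $(\,,\,)$ for the cup product. After scaling $\varpi$ by a fixed integer, $(x,\varpi(\tau))$ is a polynomial in $\Z[\tau]$ of degree at most three for every $x\in V_\Z$. Define
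\[
G(s)=\bigl(\beta(s)-e_0,\,\varpi(\tau(s))\bigr).
\]
The vector $\varpi(\tau(s))$ is orthogonal to $F^{-1}\bV_s$. We may therefore replace $\beta(s)$ by any point of $\Phi(s)$, which shows that $G$ is holomorphic.

The map $\tau\mapsto F^0\bW$ identifies $\mathbb P^1$ with $\mathbf B$. Hence $\tau$ and $G$ are the pullbacks by $\Phi$ of two rational functions on $\mathbf P$. The first is a coordinate on $\mathbf B$, and the second is not constant on the fibres of $\pi$. So $\tau$ and $G$ are algebraically independent over $\C$. In particular the image of $(\tau,G)$ in $\C^2=\R^4$ contains no semialgebraic arc, since an algebraic relation along an arc would extend to all of $\widetilde S$.

\emph{Step 3: counting.} The conjugates of $j(E_t)$ equidistribute as $|D|\to\infty$, by Duke's theorem (\cite{Duk88}, and \cite{CU04} for non-maximal orders). So there is a fixed compact subset of $S(\C)$ containing at least $d/2$ conjugates of $t$. Cover it by the images of finitely many closed discs in $\widetilde S$.

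Let $s$ be a point in one of these discs lying over a conjugate of $t$. Then $N\Delta_s$ is algebraically trivial, so by \eqref{eq:betti}
\[
N(\beta(s)-e_0)\in V_\Z+H_a(C_s^3)_\R.
\]
The second summand lies in $F^{-1}\bV_s$. Writing $\tau=\tau(s)$, we deduce that
\[
N\,G(s)\in\Z+\Z\tau+\Z\tau^2+\Z\tau^3.
\]
Now $\tau$ is imaginary quadratic of discriminant $D$ and lies in a fixed compact subset of the upper half-plane. So the leading coefficient $q$ of its minimal polynomial over $\Z$ satisfies $q\ll|D|^{1/2}$. The numbers $q\tau$ and $q^3NG(s)$ are integers of $\Q(\sqrt D)$, and $\tau$ and $G(s)$ are bounded. By Step 1 and Siegel's bound, the real and imaginary parts of $\tau$ and $G(s)$ therefore have degree at most two and height $O(d^{\kappa})$, for an absolute constant $\kappa$.

At most six conjugates of $t$ give the same value of $\tau$. By Step 2 we may apply Theorem~\ref{thm:PW} to the image of each disc under $(\tau,G)$. This yields $d\ll_\epsilon d^{\kappa\epsilon}$ for every $\epsilon>0$, and so $d$ is bounded.
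\end{proof}

\end{document}
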